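# Positive Ricci curvature, quadratic curvature decay, and infinite topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Sha–Shen conjecture in dimension four, the last open dimension. More strongly, we show that in every dimension n ≥ 4 the assumption Ric ≥ 0 allows no weakening of Abresch's integral criterion for finite topological type. We also construct a complete 5-manifold with Ric > 0 and two-sided quadratic curvature decay whose fundamental group is not finitely generated.

## 1. Introduction

Let M be a complete Riemannian manifold, and let d be the distance from a base point o. We say that M has *finite topological type* if it is homeomorphic to the interior of a compact manifold with boundary.

Abresch [A] proved that M has finite topological type if sec ≥ −λ(d), where λ is nonincreasing and ∫₀^∞ tλ(t) dt < ∞. Quadratic decay just fails this condition. Sha and Shen [SS] conjectured that Ric ≥ 0 and sec ≥ −C(1+d)⁻² together still imply finite topological type, and they proved this under Euclidean volume growth.

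The conjecture holds in dimensions at most three (see Liu [L]). Jiang and Yang disproved it in dimensions at least six [JY1] and then in dimension five [JY2]. They singled out dimension four as the remaining and most interesting case. Four-manifolds with Ric > 0 and infinite topology are known [M], even with sec bounded below [J], but not with this decay.

Milnor's conjecture states that Ric ≥ 0 forces π₁ to be finitely generated. It was disproved by Bruè, Naber and Semola in dimensions at least six [BNS1, BNS2], and by Wu and Yan in dimensions four and five [WY]. The curvature decay of the former examples is discussed in [BNS2, §4]. To my knowledge, no counterexample with quadratic decay was known in any dimension. Nor was any manifold of infinite topological type known with Ric ≥ 0 and *two-sided* quadratic decay.

**Theorem A.** Let λ: [0,∞) → (0,∞) be nonincreasing with ∫₀^∞ tλ(t) dt = ∞. There is a complete simply connected 4-manifold with

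$$\operatorname{Ric}>0,\qquad \sec\ge-\lambda(d),\qquad b_2=\infty .$$

For example, λ(t) may decay like 1/(t² log t). Applying the theorem to λ(t+π), multiplying by the unit sphere Sⁿ⁻⁴ when n ≥ 5, and using Abresch's theorem gives the following.

**Corollary.** Let n ≥ 4 and let λ > 0 be nonincreasing. Every complete n-manifold with Ric ≥ 0 and sec ≥ −λ(d) has finite topological type if and only if ∫₀^∞ tλ(t) dt < ∞.

**Theorem B.** There is a complete 5-manifold with

$$\operatorname{Ric}>0,\qquad |\nabla^j \mathrm{Rm}|\le C_j(1+d)^{-2-j}\quad(j\ge0),$$

whose fundamental group surjects onto ℤ[1/2]/ℤ. In particular π₁ is not finitely generated. Moreover b₂ = ∞.

Products with flat tori give such examples with Ric ≥ 0 in all dimensions n ≥ 5. We do not decide whether two-sided quadratic decay permits infinite topology in dimension four.

Both theorems use one four-dimensional block. It reopens a narrow cone while collapsing a circle that has fixed points, and then passes into a disc bundle over S². Paying for the reopening with a sublinearly growing fibre follows [JY1, JY2], where the fibre is a sphere. The scheme of necks and cores follows Perelman [P], and the nonnegatively curved disc bundle goes back to Cheeger [C].

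In §§2–3, the constants c, C and those implicit in O(·) are absolute.

## 2. Thinning a circle

Write points of ℂ² as (xe^{iφ₁}, ye^{iφ}), with x = r cos θ and y = r sin θ. Put u = sin²θ and s = log r. A dot denotes ∂/∂s. Let H be the half-space with coordinates (x, φ₁, y).

For a metric h on a region of H and a positive function F, put S_F = −∇²F/F. Consider g = h + f²dφ², and let U = ∂_φ/f. The curvature operator of g is block diagonal, equal to Rm_h on Λ²TH and to S_f on TH∧U. Hence

$$\operatorname{Ric}_g=(\operatorname{Ric}_h+S_f)\oplus \operatorname{tr}S_f. \tag{1}$$

For a positive function ℓ = ℓ(r), we take

$$f=y\,(1+y^2/\ell^2)^{-1/4}. \tag{2}$$

If ḡ = h + y²dφ² is smooth across y = 0, then so is g, because f² − y² is y⁴ times a smooth function.

Put z = y/ℓ, q = z²/(2(1+z²)) and κ = 1−q, so that 0 ≤ q ≤ ½ ≤ κ. Differentiating d log f = κ d log y + q d log ℓ gives

$$S_f=\kappa S_y+qS_\ell+Q\,(d\log z)^2,\qquad Q=\kappa q+z\frac{dq}{dz}\ \ge\ \frac{y^2}{4(\ell^2+y^2)}. \tag{3}$$

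Now let 0 < η < 1 and ν ≥ 0 be functions of s, and set

$$g=\frac{dr^2}{W}+r^2(d\theta^2+\cos^2\theta\,d\varphi_1^2)+f^2d\varphi^2,\qquad W=(1-\eta)(1+\nu u). \tag{4}$$

Write $p=\dot\ell/\ell$ and $\delta=|\dot\eta|+\nu+|\dot\nu|$.

**Lemma 1.** The following hold on any interval of s.

1. If ν = 0, $\dot\eta>0$, 0 ≤ p ≤ η/4 and $\dot p\le p/2$, then g and ḡ have positive curvature operator.
2. If p = η/4, ℓ ≤ r, $\nu+\dot\eta>0$ and δ ≤ cη(1−η), then Ric_g > 0 and sec_g ≥ −Cδ/r².

*Proof.* The level spheres of ḡ = dr²/W + r²g_{S³} are umbilic, with unit normal n = √W ∂_r and principal curvature √W/r. Let Π be the orthogonal projection onto span(∂_θ, ∂_φ). On the unit sphere, ∇²u = 2Π + O(u) and |du|² ≤ 4u. By the Gauss, Riccati and Codazzi equations, r² times the curvature of ḡ has these components:

- On 2-vectors tangent to the spheres, it is 1 − W = η + O(δu).
- The radial part R(·,n,n,·) is
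$$-\tfrac12\dot W-W^{1/2}\nabla^2_{S^3}W^{-1/2}=\tfrac12\dot\eta+\nu\Pi+O(\delta u).$$
- Components containing exactly one n are O(δ√u).

These determine Rm_h and S_y. The tensor r²S_ℓ has tangential part −pW, mixed part O(δ√u), and normal component

$$W(p-p^2-\dot p)-\tfrac12p\dot W. \tag{5}$$

All the error terms vanish when ν = 0.

In case 1, the expression (5) is nonnegative and κη − qpW ≥ 3η/8. So (3) proves the claim.

In case 2, discard the nonnegative last term of (3). The formulas above show that the curvature operator is at least −Cδ/r².

For the Ricci curvature, note that (5) is at least η(1−η)/8 when c is small. Also q ≥ u/4, because ℓ ≤ r. Thus the normal component of the remaining part of r²Ric is at least

$$\tfrac12(2+\kappa)\dot\eta+(1+\kappa)\nu+\tfrac1{32}u\eta(1-\eta)-C\delta u\ \ge\ \nu+\dot\eta+\tfrac1{64}u\eta(1-\eta).$$

The part tangent to the spheres, including the direction U, is at least η/2. The mixed part is O(δ√u). For small c, Cauchy–Schwarz gives

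$$r^2\operatorname{Ric}(tn+V,\,tn+V)\ge(\nu+\dot\eta)t^2+\tfrac14\eta|V|^2\qquad(V\perp n).$$

This bound extends to the axes by continuity. ∎

## 3. The block

A *collar* is a neighbourhood of the boundary of a geodesic ball, smaller than a hemisphere, in a round 4-sphere. Its metric is dr²/(1−η) + r²g_{S³} with η = r²/R². Its *radius* is r and its *slope* is √(1−η), both evaluated at the boundary. Up to scale, a collar is determined by its slope.

Given a collar and a real number k > 0, we construct a block B(k) that starts with this collar and ends with another. For k = 1 it is ℂP² minus two balls. For general k the formulas are local, and §5 explains how to choose the periods of the angles.

### Step 1. The neck

Fix η₀ < 1 larger than the value of η on the collar. Continue η with $\dot\eta>0$ and η < η₀, arranging that soon $\dot\eta\le\eta/2$.

On a fixed compact interval where this holds, take p = η/4 with a very large initial value of ℓ. Switch on (2) by multiplying ℓ⁻² by a cutoff. This is a C²-small change of the positively curved metric ḡ.

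Continue with p = η/4 and $0<\dot\eta\le\eta/2$. Choose s₀ so large that ℓ ≤ r for s ≥ s₀−1, and so that η can flatten out at the value η₀ at s₀. Once s₀ is fixed, $\dot\eta$ can be made as small as we wish on [s₀−1, s₀].

Put s_j = s₀ + j. Let μ_j > 0 be any sequence with Σμ_j = ∞. For a small c₁ > 0, define

$$\delta_j=c_1\min(\eta_j,\mu_j),\qquad \eta_{j+1}=\eta_j-\delta_j .$$

Then

$$\eta_j\to0,\qquad \limsup_{j\to\infty}\mu_j/\eta_j=\infty. \tag{6}$$

Indeed, Σδ_j < ∞, and failure of either assertion would then force Σμ_j < ∞.

Fix a smooth step function χ from 0 to 1 on [0,1], constant near the endpoints, with 0 ≤ χ′ ≤ 2. Fix a smooth β ≥ 0, supported in (−1,2), with β ≥ 3 on [0,1]. For a large integer J, set

$$\eta=\eta_j-\delta_j\chi(s-s_j)\ \text{ on }[s_j,s_{j+1}]\quad(0\le j<J),\qquad \nu=\sum_{0\le j<J}\delta_j\,\beta(s-s_j).$$

After s_J, let $\dot\eta>0$ again, keeping η ≤ 2η_J. Require $\dot\eta\le\delta_0$ on [s₀−1, s₀] and $\dot\eta\le\delta_{J-1}$ on [s_J, s_J+2].

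Keep p = η/4 until s_J+1. On [s_J+1, s_J+2], multiply p by a cutoff decreasing to zero. Finally arrange that η = r²/R², for some constant R, near r_* = e^{s_J+3}. There ℓ is a constant, and ℓ ≤ r_*.

On [s₀−1, s_J+1] we have $\nu+\dot\eta>0$ and δ ≤ C max{δ_j : |s−s_j| ≤ 2}. So Lemma 1(2) applies if c₁ is small compared with 1−η₀. It gives Ric > 0 and

$$\sec\ge-Cc_1r^{-2}\max\{\mu_j:|s-s_j|\le2\}. \tag{7}$$

The rest of the neck has positive sectional curvature, by Lemma 1(1).

### Step 2. Transition to a plane bundle

Rescale so that R = 1. Then r_*² = η(r_*) ≤ 2η_J.

Let ε > 0 be a small absolute constant. For a sufficiently large L = L(ε), there is a cutoff τ(s) equal to 1 near r_* and to 0 near Lr_*, with $|\dot\tau|+|\ddot\tau|\le\varepsilon$. Take J so large that

$$Lr_*\le\varepsilon,\qquad k^2\ell\le1. \tag{8}$$

On r_* ≤ r ≤ Lr_*, keep ℓ constant and put

$$h=g_{\rm Euc}+d\Psi^2,\qquad \Psi=\sqrt{1-x^2-\tau y^2},$$

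$$g=h+f^2\big(d\varphi+k(1-\tau)\omega\big)^2,\qquad \omega=\tfrac12\big(1-\sqrt{1-x^2}\big)\,d\varphi_1 .$$

Where τ = 1, this agrees with the end of the neck.

**Lemma 2.** This metric has Ric > 0. If k = 1, it has sec ≥ −C.

*Proof.* The metric h is induced on the graph of Ψ. In Cartesian coordinates on H, with y last,

$$|D\Psi|=O(\varepsilon),\qquad -D^2\Psi=\operatorname{diag}(1,1,\tau)+O(\varepsilon),\qquad -\Psi_y/y=\tau+O(\varepsilon).$$

The Gauss equation and the identity ∇²y = −Ψ_y D²Ψ/(1+|DΨ|²) give

$$\mathrm{Rm}_h\ge-C\varepsilon,\qquad \operatorname{Ric}_h\ge\operatorname{diag}(1,1,0)-C\varepsilon,\qquad S_y\ge-C\varepsilon .$$

Since ℓ, y ≤ ε, formulas (1) and (3) show that h + f²dφ² has sec ≥ −Cε and

$$\operatorname{Ric}|_{TH}\ge\tfrac12,\qquad \operatorname{Ric}(U,U)\ge\frac1{8(\ell^2+y^2)} .$$

The connection has curvature Ω = k d((1−τ)ω), which satisfies |Ω| ≤ Ck and |∇Ω| ≤ Ck/r. By O'Neill's formulas, the connection changes the curvature components containing exactly one U by

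$$O(f|\nabla\Omega|+|df||\Omega|)=O(kf/y).$$

It changes all other components by O(k²f²). For k = 1, both errors are bounded.

In the Ricci tensor, the first error affects only the entries between TH and U. By (8),

$$(kf/y)^2(\ell^2+y^2)=k^2\ell\sqrt{\ell^2+y^2}\le2\varepsilon .$$

In particular k²f² ≤ 2ε. Both errors are therefore absorbed when ε is small. ∎

### Step 3. The disc bundle

Where τ = 0, put x = sin ϑ. The metric becomes

$$dy^2+b^2(\sigma_1^2+\sigma_2^2)+a^2\sigma_3^2,\qquad b=2,\quad a=kf(y). \tag{9}$$

Here

$$\sigma_1^2+\sigma_2^2=\tfrac14(d\vartheta^2+\sin^2\vartheta\,d\varphi_1^2),\qquad \sigma_3=k^{-1}d\varphi+\tfrac12(1-\cos\vartheta)\,d\varphi_1,$$

and Σσ_i² is locally the metric of the unit 3-sphere.

Formula (9) defines a metric on a plane bundle over the whole sphere 0 ≤ ϑ ≤ π. We use it outside the region r ≤ Lr_* around the north pole of the zero section, up to the value y₁ at which a = 2.

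For arbitrary functions a(y) and b(y), the curvature of (9) is standard (see [GZ]). With e₀ = ∂_y and i = 1, 2,

$$K_{0i}=-\frac{b''}b,\quad K_{03}=-\frac{a''}a,\quad K_{i3}=\frac{a^2}{b^4}-\frac{a'b'}{ab},\quad K_{12}=\frac{4b^2-3a^2}{b^4}-\frac{b'^2}{b^2}. \tag{10}$$

The only other components have four distinct indices, and they are constant multiples of ζ = (a/b)′/b. By the Plücker relation, the curvature form on a decomposable 2-vector ξ is

$$\sum_{i<j}K_{ij}\xi_{ij}^2\ \pm\ 6\zeta\,\xi_{03}\xi_{12}. \tag{11}$$

For b = 2 and a = kf ≤ 2, we have K₀₃ > 0, K₁₂ ≥ ¼, and all K_{ij} ≥ 0. So Ric > 0.

**A variant for k = 1.** By (11), we also have sec ≥ 0 provided that −a″/a > (9/4)a′². For y ≤ ε this follows from (3) and f′ ≤ 1.

The condition says that G = a′e^{9a²/8}, regarded as a function of a, has negative derivative. Extend G from 0 < a ≤ f(ε) to 0 < a ≤ 3, keeping G > 0 and G′ < 0. Continue a by solving a′ = G(a)e^{−9a²/8}. Then a reaches 2 with positive slope, and the region (9) has Ric > 0 and sec ≥ 0.

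### Step 4. The outgoing collar

Perturb b slightly on [y₁−1, y₁] so that b(y₁) = 2 and b′(y₁) > 0. The boundary is now round and strictly convex. Attach a collar of radius 2, on which a = b, with slope less than min(a′(y₁), b′(y₁)).

Smooth the resulting corners of a and b by mollification, as in Perelman's gluing. Up to errors tending to zero, at each point near y₁:

- (a′, b′) is a convex combination of its two one-sided values;
- a″ and b″ are at most the same combinations of their one-sided values.

Both slopes jump downwards, so −a′b′ and −b′² are concave in the parameter of this combination, while ζ is affine. By (10), the curvature operator is at least a convex combination of the two one-sided curvature operators, minus o(1).

Thus Ric > 0 persists. In the variant for k = 1, the negative sectional curvature created in this step is as small as we like.

The outgoing radius is more than twice the incoming one. The distance between the two ends is at least c times the incoming radius.

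**Proposition 3.** For every incoming slope and every k > 0, there is a block B(k) with Ric > 0. Moreover, there is an absolute constant σ_* > 0 with the following property: for each incoming slope and all sufficiently large k, the outgoing slope can be any number in (0, σ_*].

*Proof.* Only the second assertion remains. Take μ_j = 1, and let ℓ_J be the final value of ℓ in the normalization R = 1. By construction, ℓ_J → 0 and ℓ_{J+1}/ℓ_J ≥ c. So for every large k we can choose J satisfying (8) with k²ℓ ≥ c. Then

$$a=\sqrt{k^2\ell}\;y\,(\ell^2+y^2)^{-1/4},\qquad k^2\ell\in[c,1],\quad \ell\in[0,\varepsilon].$$

We have 4 ≤ y₁ ≤ C. On [y₁−1, y₁], these functions form a compact family with a′ > 0 and a″ < 0. The perturbation in Step 4 can therefore have a fixed size. ∎

## 4. Proof of Theorem A

Start with a round ball centred at o and smaller than a hemisphere. Suppose we have a compact manifold M_i with Ric > 0 and sec ≥ −λ(d) that ends in a collar. We attach the variant of B(1). This cannot increase distances within M_i, so the bound on M_i persists.

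In the neck, W ≥ 1−η₀. Radial curves therefore show that every point of the neck or the transition region satisfies d ≤ D₀r, where D₀ depends only on M_i and η₀. Put

$$r_j=e^{s_j},\qquad D=e^3LD_0,\qquad \mu_j=r_j^2\,\lambda(Dr_j).$$

Since λ is nonincreasing and ∫ tλ(t) dt diverges, Σμ_j = ∞. For small c₁, (7) gives sec ≥ −λ(d) on the neck.

By (6), we can choose J so that (8) holds and μ_J/η_J is as large as we like. Undoing the rescaling in Lemma 2, the transition region satisfies

$$\sec\ge-\frac C{R^2}\ge-\frac{C\eta_J}{r_J^2}\ge-\frac{\mu_J}{r_J^2}=-\lambda(Dr_J)\ge-\lambda(d).$$

The region of Step 3 has sec ≥ 0. Step 4 takes place on a compact set, where λ(d) has a positive lower bound. So the required inequality holds on all of M_{i+1}.

The union of the M_i is complete, since the widths of the blocks tend to infinity. Each block is the Hopf disc bundle minus a ball. The union is therefore an infinite connected sum of copies of ℂP², which is simply connected and has b₂ = ∞. ∎

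## 5. Chains and doubling

For Theorem B we use small perturbations of finitely many local models, repeated at geometrically increasing scales. What changes from one scale to the next is the lattice of angular periods.

### Chains

A block is invariant under the group ℝ² of translations of (φ₁, φ), and its orbit space is a polygon. Each side other than the two ends has an *axis vector* in ℝ², defined up to sign. This is the Killing field that vanishes there and rotates the normal plane at unit speed.

With w = ∂_{φ₁} and v = ∂_φ, the three axis vectors are w, v and kv−w. The last two axes meet at a *corner*, the south pole of the zero section.

The two axis vectors at an end form its *frame*. They generate the standard rotations of the collar in ℂ². At the outgoing end, this follows from

$$\sum\sigma_i^2=\tfrac14d\vartheta^2+\cos^2\tfrac\vartheta2\,d\psi_1^2+\sin^2\tfrac\vartheta2\,d\psi_2^2,\qquad \psi_1=\varphi/k,\quad\psi_2=\varphi/k+\varphi_1 .$$

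Thus B(k) changes the frame by

$$(w,v)\longmapsto(w,\;kv-w).$$

The *norm of a vector in a frame* is its Euclidean norm when that frame is declared orthonormal.

A *chain* is a finite sequence of blocks, rescaled and glued along collars. Between blocks we may interchange the frame vectors or change their signs. For example, B(k) followed by B(1) realizes (w,v) ↦ (w,kv).

Let Λ be a lattice in which all the axis vectors of a chain are primitive. Dividing the angles by 2πΛ gives a Riemannian orbifold whose only possible singularities are its corners. These are cones over lens spaces. The regular part has fundamental group Λ/⟨axis vectors⟩, since the principal part is a disc times a torus and each axis kills its vector.

We may assume that the metric has constant curvature 1 near each corner (compare [GY]). Indeed, in normal coordinates it agrees with the unit sphere metric to first order. Interpolate between the two on a tiny ball, using a cutoff whose first two derivatives in log(radius) are small. The resulting Ricci tensor is arbitrarily close to a convex combination of the two positive ones, and the symmetry is preserved.

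**Lemma 4.** Fix a chain with Ric > 0. Every sufficiently small change of its axis vectors is realized by an invariant metric with Ric > 0. This metric has the same collars and the same round corner neighbourhoods, relative to the new axis vectors. All its local geometric bounds are uniform in the change.

*Proof.* Cover the orbit space by finitely many open sets. Choose them so that each meets at most one axis, or just the two axes at an end or a corner. For each set, choose T_α ∈ GL₂(ℝ) near the identity that sends the relevant axis vectors to the new ones. Patch the metrics (T_α)_*g with a fixed invariant partition of unity that has only one nonzero term near each end and each corner.

Near an axis, T_α⁻¹T_β fixes the axis vector. It therefore acts on the local model ℝ×ℂ×ℝ by a diffeomorphism

$$(t,z,\psi)\mapsto(t,\;e^{i\gamma\psi}z,\;\gamma'\psi),$$

with γ near 0 and γ′ near 1. The metrics being patched are thus smooth for the same smooth structure, and they are C^∞-close to each other. ∎

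### Doubling

Let O be a compact orbifold with isolated singularities, ending in a collar with lattice ℤ² and coordinates (X,Y) on that lattice. Let m ≥ 2 be a power of 2.

An *m-marking* is a homomorphism π₁(O_reg) → ℚ/ℤ whose pullback to this lattice is Y/m. Call a lattice vector *admissible* if it is primitive and m divides Y. An admissible vector has X odd. By van Kampen's theorem, a marking extends over any attached chain whose axis vectors are admissible.

The next lemma adjoins a square root by exchanging two copies of the incoming end, as in [BNS1, WY].

**Lemma 5.** Suppose O is m-marked, and its frame satisfies X(w) = X(v) = 1 and v−w = (0,N) with N > 0. One can attach a manifold 𝒟 with Ric > 0 so that the marking extends to a 2m-marking, with outgoing frame

$$w_1=(N-1,\,2N),\qquad w_2=(N+1,\,2N).$$

Up to scale, 𝒟 is a finite quotient of a compact manifold that depends only on the incoming slope.

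*Proof.* The frame vectors are null-homotopic, so m divides N. In particular N is even.

For k = 2, the level sets of (9) are S³/±1. Regard S³ as the unit quaternions, with the fibre circle acting on the right by e^{it}. Left multiplication L_t by e^{it} is then the flow of ∂_{ψ₁} − ∂_{ψ₂} = 2(v−w). It has period π and acts freely away from the two poles of the zero section.

Right multiplication R_j by the quaternion j is an isometric involution of the bundle. It commutes with L_t and exchanges the poles. Insert the neck and the transition region at the north pole, and their R_j-images at the south pole. This gives a manifold with two incoming collars and one outgoing collar.

The isometry γ = L_{π/(2N)}R_j has order 2N, and γ² = L_{π/N}. Its nontrivial even powers have no fixed points. Since N is even, the square of each odd power is nontrivial, so the odd powers have no fixed points either. Let 𝒟 be the quotient by ⟨γ⟩.

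The incoming boundary of 𝒟 is S³/⟨γ²⟩. This is ∂O, with γ² corresponding to the lattice vector (0,1). Sending γ to 1/(2m) extends the homomorphism.

On the outgoing round collar, conjugate j to i. Then γ becomes the rotation of ℂ² through the angles 2π(1+N)/(4N) and 2π(1−N)/(4N). Its 2N-th power is −1. The outgoing lattice is therefore generated by the standard frame w₁, w₂ and

$$e=\frac{(1+N)w_1+(1-N)w_2}{4N}.$$

In the coordinates of the statement, e = (0,1). The lattice is ℤ² because gcd(N−1, N+1) = 1. The homomorphism agrees with Y/(2m) on all three generators. ∎

## 6. An orbifold with quadratic curvature decay

**Proposition 6.** There is ρ ∈ (0,1) such that, for every ε_* > 0, there is a complete 4-orbifold O with Ric > 0 and the following properties. It is a union of consecutive compact pieces O_i with scales t_i, where t_{i+1} ≥ 2t_i for i ≥ 1.

1. After division of lengths by t_i, the pieces have uniform bounds on diameter and on each |∇ʲRm|. For i ≥ 1, their two ends are a uniformly positive distance apart.
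2. Every piece contains a corner, and all singular points are corners. The corners in O_i have disjoint neighbourhoods that are quotients of the ball of radius ρt_i in the sphere of radius t_i.
3. There is a surjective homomorphism Φ: π₁(O_reg) → ℤ[1/2]/ℤ.
4. At each corner in O_i, the axis vectors ξ, ξ′ are primitive, and |det(ξ,ξ′)| ≤ C^{i+1} with C independent of i. Some nonzero lattice vector E with Φ(E) = 0 has norm at most ε_* in the frame (ξ,ξ′).

*Proof.* We choose finitely many models and then assemble them.

**Two standard chains.** Fix a block B(1) with incoming slope σ_* and outgoing slope σ ≤ σ_*. By Proposition 3, for a sufficiently large K there are chains, with slope σ at both ends, realizing

$$P_+:(w,v)\mapsto(K^2w,\,Kv),\qquad P_-:(w,v)\mapsto(w/2,\,Kv).$$

Here each multiplication of a frame vector by K is a block B(K) ending with slope σ_*, followed by the fixed B(1). In P₋, the halving of w comes first.

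Let C₀ bound the norms of all axis vectors of P_± in the incoming frame. Below, the axis vectors of these chains will be moved by at most C(K)ε₁. Fix ε₁ > 0 so small that such errors are below 1/10 and Lemma 4 applies.

**Rounding to admissible vectors.** Let E be (0,m) or (m,2m). Write vectors as α(1,0) + βE. Thus α is the functional X in the first case and X − Y/2 in the second. If α and β are coprime integers and α is odd, the vector is admissible.

There is a constant A ≥ 1, independent of m, with the following property.

> (∗) Suppose a real frame (w,v) satisfies α(v) = 0 and |α(w)| ≥ A, and E has norm at most ε₁/4 in it. Then every vector of norm at most C₀ is within ε₁ of an admissible vector.

Indeed, by the prime number theorem, the gaps between primes up to T are o(T). So by adding a multiple of w of norm at most ε₁/2, we can make |α| an odd prime. Changing β by at most 2 then makes β an integer not divisible by that prime.

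**Junctions.** For each pair of positive odd integers n₁, n₂ ≤ 3A, fix a sequence

$$B\big((n_1+1)/n_2\big),\qquad B(2/n_1),\qquad \mathcal D,\qquad B(K')$$

with slope σ at both ends. Here K′ is an even integer with K′−1 ≥ max(A, 1/ε₁). It is chosen large enough for Proposition 3 to apply in each of these finitely many cases.

Normalize all models to have incoming radius 1, with curvature 1 near their corners. This determines ρ. Finally, let ε₂ be very small in terms of the models and ε_*.

**The induction.** Call an m-marked orbifold *prepared* if:

- its outgoing slope is σ;
- both frame vectors have |X| ≤ 3A;
- the vector (0,m) has norm at most ε₂ in the frame.

To start, take m = 2 and the quotient of a ball in the unit sphere with frame (1,0), (1,N), where N is large and even. Its centre is a corner. We now extend any prepared m-marked orbifold to a prepared 2m-marked one.

*(a) Double the marking.* After sign changes, the frame has X(w) = n₁ and X(v) = n₂, both positive and odd. The first two blocks of the corresponding junction introduce the axis vectors

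$$v'=\frac{n_1+1}{n_2}\,v-w,\qquad w'=\frac2{n_1}\,w-v'.$$

Both have X = 1. Change their Y-coordinates by at most m to make them admissible. This is a change of norm at most ε₂, so Lemma 4 applies. After an interchange if necessary, their difference is (0,N), with 0 < m/N ≤ Cε₂.

Attach 𝒟, and from now on write m for the doubled value. The vector

$$E=(m,2m)=\frac{m}{2N}(w_1+w_2)$$

has norm at most Cε₂. For α = X − Y/2, we have α(w₁) = −1 and α(w₂) = 1.

The block B(K′) introduces K′w₂ + w₁, whose α-value is the odd number K′−1. Adding at most K′ times E makes this vector admissible, and Lemma 4 applies again. We obtain an admissible frame (w,v) of slope σ, with α(w) = K′−1 and α(v) = −1. In this frame E still has norm at most Cε₂.

*(b) Collapse both directions.* We describe an ideal sequence of real frames, and round it afterwards. Start with

$$\Big(w,\ v-\frac{\alpha(v)}{\alpha(w)}\,w\Big),$$

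which is within ε₁ of the actual frame. Apply P₊ repeatedly. Every resulting frame satisfies the hypotheses of (∗) for E = (m,2m).

Initially X(w) is odd, hence nonzero. So along this sequence |X(w)| → ∞ and X(v)/X(w) → 0, while the norm of each fixed vector tends to zero. Stop when |X(w)| ≥ 2A, |X(v)/X(w)| ≤ ε₁, and (0,m) has norm at most ε₂/10.

*(c) Reopen one direction.* Move the ideal v into ker X by subtracting (X(v)/X(w))w. Apply P₋ repeatedly until A ≤ |X(w)| < 2A. The vector (0,m) is now parallel to v, so its norm decreases at each step. All these frames satisfy the hypotheses of (∗) for E = (0,m).

*(d) Round.* By (∗), replace each new axis vector in (b) and (c) by an admissible one. Each chain P_± replaces both frame vectors, so each axis belongs to at most two consecutive chains. The errors in any one chain, including those from the two adjustments of v, are therefore at most C(K)ε₁.

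Lemma 4 realizes the rounded chains, with matching collars. The last frame has |X| ≤ 3A, and (0,m) has norm at most ε₂ in it. So the result is prepared.

**Conclusion.** Iterate. The pieces are the initial ball, the junctions, and the copies of P_±. For i ≥ 1, let t_i be the incoming radius of O_i, and let t₀ = 1.

Properties 1 and 2 hold because there are finitely many models and Lemma 4 is uniform. The torus orbits have uniformly bounded rescaled diameter, because the lattice contains the frame vectors. Completeness follows from property 1. The compatible markings give property 3.

Each piece multiplies the index of the frame in the lattice by a bounded factor. The frames at its corners are uniformly equivalent to the frames at the ends of the chain containing them. Throughout the construction, one of the vectors (0,m) and (m,2m) has norm at most Cε₂, and both lie in the kernel of the marking. This proves property 4. ∎

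## 7. Proof of Theorem B

We multiply O by a circle and remove the singularities by Dehn filling. The local model is that of Sha and Yang [SY]. We include its short proof.

**Lemma 7.** Given ρ ∈ (0,1), there are b₀ > 0 and a metric

$$dt^2+a(t)^2g_{S^3}+b(t)^2d\psi^2,\qquad 0\le t\le t'',$$

on S³×D² with the following properties, for some t′ < t″. It has Ric > 0 for t < t′. For t ≥ t′, it is the product of a circle of radius b₀ with a neighbourhood of the boundary of the ρ-ball in the unit 4-sphere.

*Proof.* The Ricci eigenvalues in the directions ∂_t, ∂_ψ and TS³ are

$$-\frac{3a''}a-\frac{b''}b,\qquad -\frac{(a^3b')'}{a^3b},\qquad \frac{2(1-a'^2)}{a^2}-\frac{a''}a-\frac{a'b'}{ab}.$$

Choose cos(ρ/2) < γ < 1 and 2 < α < 2/γ². Solve

$$a''=\tfrac12\alpha\gamma^2a^{-\alpha-1},\qquad a(0)=1,\quad a'(0)=0,$$

and put b = 2a′/(αγ²). The metric is smooth at t = 0, and a′² = γ²(1−a^{−α}). The first two eigenvalues equal (α−2)a″/a > 0. The third is at least (2−αγ²)/a² > 0.

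Stop at a point where a′ > cos(ρ/2), and rescale so that a = sin(ρ/2) there. Continue a as a translate of the sine function with slope cos(ρ/2), and smooth the concave corner. Decreasing a′ and a″ does not decrease any of the eigenvalues, so Ric > 0 persists nearby.

Then multiply b′ by a cutoff decreasing to zero on a very short interval. The first and third eigenvalues stay positive. The second stays positive until the cutoff vanishes. ∎

**Filling.** Take O from Proposition 6, with ε_* small in terms of the model of Lemma 7. Form its product with a circle of small constant radius r₀. Near a corner in O_i, the lattice of angular periods is now ℤ²⊕ℤ.

The model of Lemma 7, scaled by t_i, locally matches the product metric. Its axis vectors are ξ, ξ′ and (0,T_i), where T_i = b₀t_i/r₀. We replace the last vector by (E,P). Here E comes from property 4, and P is a prime satisfying

$$|P/T_i-1|\le\varepsilon_*,\qquad P\nmid\det(E,\xi)\det(E,\xi').$$

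Such a prime exists. The two determinants are nonzero, since E is shorter than the primitive vectors ξ and ξ′. By property 4, their product has O(i+1) prime factors. On the other hand T_i ≥ c2^i/r₀. For sufficiently small r₀, the prime number theorem supplies enough primes in the required interval, for all i at once.

In the basis ξ, ξ′, (0,T_i), the linear map that fixes ξ and ξ′ and sends (0,T_i) to (E,P) is O(ε_*)-close to the identity. Use the pushed-forward model metric near t = 0 and the original one near t = t′. Interpolate on a fixed compact subinterval of (0,t′), as in Lemma 4. The Ricci curvature remains positive there.

The filling is the quotient of S³×D² by the finite group ℤ³/⟨ξ, ξ′, (E,P)⟩. This group acts freely provided each of the pairs {ξ, (E,P)} and {ξ′, (E,P)} extends to a basis of ℤ³. The image of (E,P) in ℤ³/ℤξ ≅ ℤ² is (±det(E,ξ), P), which is primitive. The same holds for ξ′.

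After filling at every corner, we obtain a smooth complete 5-manifold M with Ric ≥ 0.

**Decay.** On the part of M corresponding to O_i, including its fillings,

$$|\nabla^j\mathrm{Rm}|\le C_jt_i^{-2-j},\qquad d\le C\sum_{l\le i}t_l\le Ct_i .$$

This is the asserted decay.

**Topology.** Extend Φ by zero on the circle factor. It vanishes on every filling vector (E,P). By van Kampen's theorem, it induces a surjection π₁(M) → ℤ[1/2]/ℤ.

Each block has Euler characteristic 1, from its single corner, and it has b₁ = 0 and b₃ = 1. Hence it has b₂ = 1. All gluings in O are along rational homology spheres, so b₂(O) = ∞.

Let O° be O with the corner balls removed. Consider the inclusion O°×{pt} → M, followed by the map M → O that collapses the circle and the fillings. The composite is an isomorphism on H₂(·;ℚ). Thus b₂(M) = ∞.

**Strict positivity.** We finish with a local deformation in the spirit of Ehrlich [E]. Let Z ⊂ O be the closed region over which the metric is still a product. The only null direction of Ric is the circle direction over Z.

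Near Z×S¹, the metric is a warped product g′ + b²dψ² over an open 4-manifold V ⊃ Z. The Ricci eigenvalue in the circle direction is −Δb/b.

Every piece contains a filling. So Z has a locally finite cover by connected, relatively compact smooth domains V_i ⊂ V, each of which meets V∖Z. Choose a Morse function F_i > 0 on V_i that vanishes with nonzero gradient on ∂V_i. Move its critical points into V_i∖Z by an isotopy.

For large c_i, the function e^{−c_i/F_i}, extended by zero, is subharmonic near Z and strictly subharmonic on Z∩V_i. Replace b by

$$b-\sum_i\epsilon_i\,e^{-c_i/F_i}.$$

The circle eigenvalue becomes positive over Z. If the numbers ϵ_i > 0 decrease sufficiently fast, all the other strict Ricci inequalities persist, as do completeness and the decay estimates. Hence Ric > 0 everywhere. ∎

## References

[A] U. Abresch, *Lower curvature bounds, Toponogov's theorem, and bounded topology I, II*, Ann. Sci. École Norm. Sup. 18 (1985) and 20 (1987).

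[BNS1] E. Bruè, A. Naber, D. Semola, *Fundamental groups and the Milnor conjecture*, Ann. of Math. (2025); arXiv:2303.15347.

[BNS2] E. Bruè, A. Naber, D. Semola, *Six dimensional counterexample to the Milnor conjecture*, arXiv:2311.12155.

[C] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Differential Geom. 8 (1973).

[E] P. Ehrlich, *Metric deformations of curvature I*, Geom. Dedicata 5 (1976).

[GY] L. Z. Gao, S.-T. Yau, *The existence of negatively Ricci curved metrics on three manifolds*, Invent. Math. 85 (1986).

[GZ] K. Grove, W. Ziller, *Cohomogeneity one manifolds with positive Ricci curvature*, Invent. Math. 149 (2002).

[J] H. Jiang, *Examples of open manifolds with almost quadratic volume growth and infinite Betti numbers*, arXiv:2505.20599.

[JY1] H. Jiang, Y.-H. Yang, *Examples of manifolds of positive Ricci curvature with quadratically nonnegatively curved infinity and infinite topological type*, arXiv:1711.10444.

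[JY2] H. Jiang, Y.-H. Yang, *Manifolds of positive Ricci curvature, quadratically asymptotically nonnegative curvature, and infinite Betti numbers*, arXiv:1905.01616.

[L] G. Liu, *3-manifolds with nonnegative Ricci curvature*, Invent. Math. 193 (2013).

[M] X. Menguy, *Noncollapsing examples with positive Ricci curvature and infinite topological type*, Geom. Funct. Anal. 10 (2000).

[P] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in Comparison Geometry, MSRI Publ. 30 (1997).

[SS] J.-P. Sha, Z. Shen, *Complete manifolds with nonnegative Ricci curvature and quadratically nonnegatively curved infinity*, Amer. J. Math. 119 (1997).

[SY] J.-P. Sha, D. Yang, *Positive Ricci curvature on the connected sums of Sⁿ×Sᵐ*, J. Differential Geom. 33 (1991).

[WY] N. Wu, Z. Yan, *Prüfer 2-group and Milnor's conjecture on fundamental groups*, arXiv:2608.15505.
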